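# Curvature and Betti numbers via nested balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed $n$-manifold of nonnegative sectional curvature has total Betti number at most $\exp(O(n\log n))$ over every field. Gromov conjectured the bound $2^n$, and the best earlier estimate known to us is Abresch's $\exp(O(n^3))$. The method replaces the homology of a set by the image of the map induced by a nested pair. We bound the rank of this image for arbitrary subsets of a manifold with a lower curvature bound. We then give two applications: (1) the total Betti number of the manifold, and (2) the persistent homology of level sets of Lipschitz functions.

## 1. Introduction

A classical problem in Riemannian geometry asks how much homology a nonnegatively curved manifold can have. It is formulated as follows. For a field $\mathbb F$, write $b(M)=\sum_k\dim H_k(M;\mathbb F)$. Let $\beta(n)$ be the supremum of $b(M)$ over all fields and all closed connected $n$-manifolds with sectional curvature $\sec\ge0$. The problem is to determine how $\beta(n)$ grows. The flat torus shows that $\beta(n)\ge2^n$. Gromov [8] proved that $\beta(n)$ is finite and conjectured that the torus is extremal.

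Gromov's bound was doubly exponential in $n$. Abresch [1] reduced it to $\exp(O(n^3))$, and we know of no later improvement in general. Weiss [13] obtained related bounds for dominating cell complexes, and Yamaguchi [14] gave an approach through collapsing theory. No such bound holds under positive Ricci curvature [12]. For simply connected manifolds and rational coefficients, the bound $2^n$ would follow from Bott's ellipticity conjecture (see [6, Part VI] for elliptic spaces).

The main objective of this paper is to prove that
$$2^n\le\beta(n)\le(1000n)^{1600n}.\tag{1.1}$$
Thus $\log\beta(n)=n^{1+o(1)}$, where the earlier bounds allowed any exponent between $1$ and $3$. We do not prove the conjectured value $2^n$: a factor of order $\log n$ remains in the exponent.

A natural approach is to cover $M$ by small balls and use the Mayer–Vietoris sequence. The difficulty is that a lower curvature bound does not control the homology of an individual ball, or of an intersection of balls. Bobrowski, Mukherjee and Taylor [3] meet the same difficulty in statistics, where an estimated level set has arbitrary spurious homology. They take two nested estimates and keep only the image of the induced map. This map factors through a set whose homology is understood, and so the spurious classes disappear.

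This filtering principle is the basis of our proof. For balls, the rank of such an image already appears in [8] under the name *content*. In that approach and its refinements, a ball is covered by balls that are smaller by a factor exponential in $n$. This takes $\exp(O(n^2))$ balls, and in Abresch's version it is repeated $O(n)$ times. We make two changes.

First, we use very thin nested pairs, with ratio of radii $1+1/(1000n)$. We build the nerve at a finer scale, so that all the balls in one simplex are nearly concentric. Their intersection can then be filtered through a thin pair, and each subdivision loses only a polynomial factor in scale.

Second, we move the nested pairs along a gradient flow before the next subdivision. We choose their positions so that the distance functions from earlier scales are nearly constant on the set still to be covered. The covers at different scales then combine into a bounded number of product sets, each of which fits in a single ball. Hence the *product* of all their sizes is $n^{O(n)}$.

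Several tools come from earlier work. Lemma A.6 is a form of the Mayer–Vietoris rank inequality of [8, 1]. Lemma A.5 uses the region-growing method from distributed computing [2]. Our deformations are related to those of Cheeger–Gromoll [5] and Grove–Shiohama [9], and to gradient flows of semiconcave functions [11]. The qualitative fact that rescaling at a collapsed fiber adds new dimensions is used in [14]. Lemma A.4 is a finite, quantitative counterpart of it.

Section 2 recalls the topological and geometric background. Section 3 states the results, and Section 4 describes the procedure behind them. We conclude in Section 5. All proofs are in the Appendix.

## 2. Topological and geometric preliminaries

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$ with $\sec\ge-1$. Homology is singular homology over a fixed field. We write $|xy|$ for distance and $B(x,r)$ for the open ball. For $A\subset M$ we put
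$$U(A,s)=\bigcup_{x\in A}B(x,s),$$
and $\operatorname{cov}(A,s)$ denotes the least number of balls of radius $s$ that cover $A$. A set is *$\delta$-separated* if its distinct points are at distance at least $\delta$.

### 2.1. Persistent homology

For $X\subset Y$, the *total persistent Betti number* is
$$b(X,Y)=\dim\operatorname{Im}\big(H_*(X)\to H_*(Y)\big).$$
It is not the dimension of a relative homology group. Note that $b(M,M)=b(M)$.

We use the filtering principle in the following form. If a map is homotopic to a composite
$$X\to X'\hookrightarrow Y'\to Y,$$
then its rank in homology is at most $b(X',Y')$. Nothing needs to be known about the homology of $X$ or $Y$.

### 2.2. Comparison geometry

Put
$$\psi(x,y)=\cosh|xy|-1.$$
For $|xy|\le1$ we have $|xy|^2/2\le\psi(x,y)\le|xy|^2$. We use the following standard facts; see [10] for comparison and packing.

**Comparison.** For each $q$, the function $f=\cosh|q\,\cdot|$ satisfies $\operatorname{Hess}f\le f$ in the support sense. This has two consequences.

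Let $y$ lie on a minimizing geodesic from $z$ to $q$, with $\sinh|zy|=t\sinh|yq|$ and $t>0$. Then for every $p$,
$$\Lambda\cosh|py|\ge\cosh|pz|+t\cosh|pq|,\qquad \Lambda=\sqrt{1+t^2+2t\cosh|zq|}.\tag{2.1}$$
This is Toponogov's inequality. It is an equality in the hyperboloid model, where $y=(z+tq)/\Lambda$.

Next let $q=\exp_p\zeta$ with $|\zeta|=|pq|$. Suppose that $\exp_p(s\xi)$ stays within distance $1/5$ of $q$ for $0\le s\le1$. The first variation formula and the Hessian bound give
$$\psi(\exp_p\xi,q)\le\psi(p,q)-\frac{\sinh|\zeta|}{|\zeta|}\langle\zeta,\xi\rangle+0.55|\xi|^2.\tag{2.2}$$
The fraction is read as $1$ when $\zeta=0$.

**Packing.** If $0<\delta\le R\le1$, a $\delta$-separated subset of a closed ball of radius $R$ has at most
$$(13R/\delta)^n\tag{2.3}$$
points. Indeed, the Bishop–Gromov inequality bounds their number by $V(2.5R)/V(\delta/2)$, where $V(a)=\int_0^a\sinh^{n-1}t\,dt$.

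**Smoothing** (Greene–Wu [7]). Let $f,\lambda$ be continuous functions on $M$ with $\operatorname{Hess}f\le\lambda$ in the support sense. For each $\varepsilon>0$ there is a smooth function $\tilde f$ such that
$$|\tilde f-f|<\varepsilon,\qquad\operatorname{Hess}\tilde f\le\lambda+\varepsilon.\tag{2.4}$$

## 3. Main results

An arbitrary subset of $M$ can have arbitrarily large homology. Our main result bounds the part that survives in a neighborhood.

**Theorem 3.1.** *Let $M$ be a closed connected $n$-manifold with $n\ge2$ and $\sec\ge-1$. For every $A\subset M$, every $0<s\le1$, and every coefficient field,*
$$b\big(A,U(A,s)\big)\le(1000n)^{1570n}\operatorname{cov}(A,s).$$

There is no assumption on volume, injectivity radius, or curvature from above. We have not tried to optimize the numerical constants.

### 3.1. An application to the total Betti number

Taking $A=M$ gives the following.

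**Theorem 3.2.** *Let $M$ be a closed connected $n$-manifold with $n\ge2$, $\sec\ge-\kappa^2$, and diameter at most $D$, where $\kappa\ge0$. Over every field,*
$$b(M)\le(1000n)^{1600n}\,e^{(n-1)\kappa D}.$$
*In particular, (1.1) holds and $\log\beta(n)=n^{1+o(1)}$.*

**Remark.** By the soul theorem [5], the bound for $\kappa=0$ also holds for complete connected noncompact manifolds with $\sec\ge0$.

### 3.2. An application to level sets

For $f:M\to\mathbb R$, let $D_L=\{f\ge L\}$.

**Theorem 3.3.** *Let $M$ be as in Theorem 3.1 and let $f$ be $1$-Lipschitz. For every $L$ and every $0<\varepsilon\le1/2$,*
$$b(D_{L+\varepsilon},D_{L-\varepsilon})\le(1000n)^{1570n}\operatorname{cov}(D_{L+\varepsilon},2\varepsilon).$$

When $f$ is tame, the left side counts the bars, in all degrees, that contain $[L-\varepsilon,L+\varepsilon]$.

## 4. The descent procedure

This section explains the structure of the proof. Put
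$$N=1000n,\qquad\theta=1/N,\qquad c(x,r)=b\big(B(x,r),B(x,(1+\theta)r)\big).$$
One subdivision reduces Theorem 3.1 to a bound on $c(x,r)$ for small $r$. We obtain that bound by repeating the following steps.

1. Deform $B(x,r)$ into a *core*. No point of the core is appreciably closer than $x$ to any distant point.
2. Choose a net $Z$ in the core, at a scale polynomially smaller than $r$.
3. Move the net along a gradient flow, and select a smaller ball with $c(x,r)\le|Z|^2c(x',r')$.

Below the injectivity radius we have $c=1$. It therefore suffices to bound the product of the sizes of the nets.

A small flat torus with circle lengths $\ell_1,\dots,\ell_n$ shows why this product should be moderate. The core at scale $r$ has width $O(r^2/\ell_i)$ in the $i$th direction. A circle much longer than $r$ is thus invisible to the net, and so is a circle much shorter than $r$. Each circle matters during only a bounded number of steps. Covering the whole ball would instead pay for every long circle at every step.

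On a general manifold, the core gives only a one-sided bound on distance functions. To obtain the other side, we carry a measure $w$ supported on points from earlier scales. We keep $x$ close to a local maximum of the potential
$$P_w(y)=\int\psi(y,q)\,dw(q).$$
On the core, no distance can drop much, and their weighted sum cannot rise much. Hence most of the distances are nearly constant.

The flow in step 3 restores this property at the next center. The key estimate is that the radius shrinks by about $N^{-32}$, while the old weights shrink by only $N^{-24}$. Relative precision therefore improves by about $N^8$ per step. After ten steps it is good enough to form the product of the new net with an old one.

## 5. Conclusion

We have bounded the homology that survives between a set and its neighborhood under a lower sectional curvature bound. This determines the logarithm of Gromov's constant up to a factor of order $\log n$.

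One source of that factor is the Mayer–Vietoris argument, which uses $n+1$ nested enlargements and so forces a net finer than $r/n$. We do not know how to avoid this. Our method gives neither a bound $C^n$ nor the conjectured value $2^n$.

## Appendix: Proofs

### A.1. Some definitions and lemmas

Keep $N$, $\theta$ and $c(x,r)$ as in Section 4, and put
$$h=N^{-3},\qquad t_j=(j+1)h,\qquad T=t_{n+1}\le N^{-2}/500.$$
The number $c(x,r)$ is finite, because a compact smooth domain lies between the two balls.

The first lemma reduces a union of balls to a single thin pair. It also allows us to choose where along a flow that pair is placed.

**Lemma A.1 (Subdivision).** *Let $0<\rho\le N^{-4}$ and $\delta=N^{-4}\rho$. Let $Z$ be a nonempty $\delta$-separated set. Let $\Phi_t$ be a smooth flow on $M$ such that*
$$\Phi_{t'-t}\big(B(\Phi_tz,s)\big)\subset B\big(\Phi_{t'}z,(1+\theta/4)s\big)\tag{A.1}$$
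*for $z\in Z$, $0\le t\le t'\le T$ and $0<s\le4\rho$. Suppose that $Y$ contains $B(\Phi_tz,5\rho)$ for all $z\in Z$ and $0\le t\le T$.*

*Choose any times $t(z,j)\in[t_j,t_{j+1}]$, for $z\in Z$ and $0\le j\le n$. Then for some $z$, $j$ and $r'\in[\rho,2\rho]$,*
$$b\big(U(Z,\delta),Y\big)\le\min\{2|Z|,|Z|^2\}\;c\big(\Phi_{t(z,j)}z,r'\big).$$

For the next three lemmas, fix a ball $O\subset M$ of radius $1/10$. We consider only pairs $(x,r)$ with
$$0<r\le N^{-3},\qquad B(x,N^2r)\subset O.\tag{A.2}$$
The *core* of such a pair is
$$K(x,r)=\Big\{z:\ |xz|\le(1+\theta/4)r,\quad \psi(z,q)\ge\psi(x,q)-r^2\ \text{ for all }q\in O\Big\}.$$
It is compact and contains $x$.

**Lemma A.2 (Core).** *The inclusion $B(x,r)\hookrightarrow B(x,(1+\theta)r)$ is homotopic to a map with image in $K(x,r)$.*

A triple $(x,r,w)$ is *balanced* if (A.2) holds, $w$ is a finitely supported nonnegative measure on $O$ of mass at most $1$, and
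$$P_w(y)\le P_w(x)+5r^2\qquad\text{for all }y\in B(x,2r).\tag{A.3}$$

**Lemma A.3 (Descent).** *Let $(x,r,w)$ be balanced. Let $Z$ be a maximal $N^{-36}r$-separated subset of $K(x,r)$. Let $\nu$ be a finitely supported probability measure on $B(x,N^2r)$. There is a balanced triple $(x',r',w')$ such that:*

1. *$N^{-32}r\le r'\le2N^{-32}r$ and $B(x',(1+\theta)r')\subset B(x,(1+\theta)r)$;*
2. *$w'\ge N^{-24}(w+N^{-2}\nu)$;*
3. *$c(x,r)\le|Z|^2c(x',r')$.*

For an integer $1\le k\le N^2/10$, a *frame of order $k$ at $(x,r)$* is a nonempty finite set $Q\subset B(x,5kr)$ such that
$$\psi(q,q')\ge\Big(1-\frac{5k}{N^2}\Big)\frac{(N^{-36}r)^2}{2}\qquad\text{for distinct }q,q'\in Q.$$
A frame is $\frac12N^{-36}r$-separated and lies in $B(x,N^2r/2)$. By (2.3), every frame therefore satisfies
$$|Q|\le(13N^{38})^n\le N^{39n}.\tag{A.4}$$
We write $\nu_Q$ for the uniform probability measure on $Q$.

**Lemma A.4 (Products).** *Let $(x,r,w)$ be balanced. Let $Q$ be a frame of order $k\le N^2/10-1$ at $(\bar x,\bar r)$. Suppose that for some integer $g\ge10$,*
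$$r\le(2N^{-32})^g\bar r,\qquad B(x,(1+\theta)r)\subset B(\bar x,2\bar r),\qquad w\ge N^{-24g-2}\nu_Q.$$
*Then for every nonempty $N^{-36}r$-separated set $Z\subset K(x,r)$, there is a frame of order $k+1$ at $(x,r)$ with at least $\frac34|Z||Q|$ points.*

### A.2. Proving the theorems

**Proof of Theorem 3.1.** We first show that
$$c(x_0,r_0)\le N^{1560n}\qquad\text{for all }x_0\in M,\ 0<r_0\le N^{-3}.\tag{A.5}$$
Put $O=B(x_0,1/10)$ and $w_0=0$. Then $(x_0,r_0,w_0)$ is balanced. We construct balanced triples $(x_j,r_j,w_j)$ by induction.

Given the $j$th triple, choose a maximal $N^{-36}r_j$-separated set $Z_j\subset K(x_j,r_j)$. Call $j$ a *splitting step* if $|Z_j|\ge2$. If $j$ is not splitting, let $\nu_j$ be the unit mass at $x_j$. If it is splitting, we define a frame $Q_j$ at $(x_j,r_j)$ as follows, and put $\nu_j=\nu_{Q_j}$.

- If no earlier splitting step is congruent to $j$ modulo $10$, let $Q_j=Z_j$. This is a frame of order $1$.
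- Otherwise let $i$ be the latest such step. Apply Lemma A.4 to $Q_i$ and $Z_j$, with $g=j-i$, to obtain $Q_j$.

Lemma A.3, applied with $Z_j$ and $\nu_j$, then gives the next triple.

We check that Lemma A.4 applies in the second case. Its three displayed hypotheses follow by iterating parts 1 and 2 of Lemma A.3. Each earlier application multiplied the size of a frame by at least $3/2$. So if $Q_i$ has order $k$, then $(3/2)^k\le|Q_i|\le N^{39n}$. This gives
$$k\le97n\log N\le N^2/10-1,$$
as required.

Since $\frac34m\ge\sqrt m$ for $m\ge2$, we have $|Q_j|\ge|Z_j|^{1/2}|Q_i|$. Steps that are not splitting have $|Z_j|=1$. Hence (A.4) gives, for every $J$ and every residue $a$,
$$\prod_{j<J,\ j\equiv a\ (\mathrm{mod}\ 10)}|Z_j|^{1/2}\le N^{39n}.$$
For large $J$, the radius $r_J$ is less than the injectivity radius of $M$. Then $B(x_J,r_J)$ is contractible and $c(x_J,r_J)=1$. Part 3 of Lemma A.3 now yields
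$$c(x_0,r_0)\le\prod_{j<J}|Z_j|^2\le\big(N^{39n}\big)^{40}.$$
This is (A.5).

Now let $A$ be nonempty and $0<s\le1$. Put $\rho=N^{-4}s$ and $\delta=N^{-8}s$. Let $Z$ be a maximal $\delta$-separated subset of $A$. Then $A\subset U(Z,\delta)$, and (2.3) gives
$$2|Z|\le2(13N^8)^n\operatorname{cov}(A,s)\le N^{9n}\operatorname{cov}(A,s).$$
Apply Lemma A.1 with the identity flow and $Y=U(A,s)$. The resulting radius is at most $2\rho\le N^{-3}$, so (A.5) applies. We obtain
$$b(A,U(A,s))\le N^{1569n}\operatorname{cov}(A,s).\qquad\square$$

**Proof of Theorem 3.2.** Suppose first that $\kappa=1$. If $D<1$, then $\operatorname{cov}(M,1)=1$. Otherwise, the Bishop–Gromov inequality applied to a maximal $1$-separated set gives
$$\operatorname{cov}(M,1)\le\frac{V(D)}{V(1/2)}\le n2^n\,\frac{e^{(n-1)D}}{(n-1)2^{n-1}}\le4e^{(n-1)D}.$$
Theorem 3.1 with $A=M$ and $s=1$ proves the claim. The case $\kappa>0$ follows by rescaling, and the case $\kappa=0$ by letting $\kappa\downarrow0$. $\square$

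**Proof of Theorem 3.3.** We have $D_{L+\varepsilon}\subset U(D_{L+\varepsilon},2\varepsilon)\subset D_{L-\varepsilon}$. Apply Theorem 3.1 to the first inclusion. $\square$

### A.3. Proving the lemmas

The proof of Lemma A.1 needs a cover with few nonempty intersections, and an algebraic estimate. For a family of sets $(V_a)$ and a set of indices $\sigma$, write $V_\sigma=\bigcap_{a\in\sigma}V_a$.

**Lemma A.5.** *Let $Z$ be a nonempty $\delta$-separated set, where $\delta\le N^{-8}$. There are finitely many open sets $V_a\subset B(z_a,2N^2\delta)$, with $z_a\in Z$, whose union is $U(Z,\delta)$ and whose nerve has at most $\min\{2|Z|,|Z|^2\}$ simplices.*

**Proof.** Put $m=N^2$. By (2.3), a closed ball of radius $2m\delta$ contains at most $(26m)^n<(3/2)^m$ points of $Z$.

Give every point of $Z$ weight $1$, and remove clusters one at a time. At stage $a$, let $z_a$ be a remaining point of largest weight. Let $\omega_k$ be the total weight of the remaining points at distance at most $2k\delta$ from $z_a$. Then $\omega_m<(3/2)^m\omega_0$, so some $k<m$ satisfies
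$$\omega_{k+1}\le\tfrac32\omega_k.$$
Remove the cluster $Z_a$ of points counted by $\omega_k$. Double the weight of each point counted by $\omega_{k+1}$ but not by $\omega_k$.

Each stage adds at most half as much weight as it removes. Let $S$ be the sum of the weights of all points at the times of their removal. Then $S\le|Z|+S/2$, so $S\le2|Z|$.

Put $V_a=U(Z_a,\delta)$. Consider a simplex $\sigma$ of the nerve and a point $y\in V_\sigma$. Let $a^*$ be the last stage in $\sigma$, and choose $z\in Z_{a^*}$ with $|yz|<\delta$. For every other $a\in\sigma$, the point $z$ survived stage $a$ and lies within $2\delta$ of $Z_a$. Its weight was therefore doubled at stage $a$.

Thus $\sigma$ is determined by $z$ and a subset of the stages at which the weight of $z$ was doubled. The number of such subsets is the final weight of $z$. So the nerve has at most $S\le2|Z|$ simplices. If $|Z|=1$, it has exactly one. $\square$

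**Lemma A.6.** *Let $(V_a)$ be a finite family of open subsets of $M$, with union $V$ and nerve $\mathcal N$. Let $W_a^j\subset Y$ be open subsets of $M$, for $0\le j\le n+1$. Let $F:M\to M$ be continuous, with $F(V_a)\subset W_a^0$ and $F(W_a^j)\subset W_a^{j+1}$ for $j\le n$. Then the rank of $(F^{n+2})_*:H_*(V)\to H_*(Y)$ is at most*
$$\sum_{p=0}^n\ \sum_{\sigma\in\mathcal N,\ \dim\sigma=p}\operatorname{rank}\Big(F_*:H_*(W_\sigma^{n-p})\to H_*(W_\sigma^{n-p+1})\Big).$$

The sum is over the nerve of the original family. New intersections among the enlarged sets do not contribute.

**Proof.** Consider a commutative diagram of vector spaces with exact rows $A_i\to B_i\to C_i$, for $i=0,1,2$, and with maps from each row to the next. Then
$$\operatorname{rank}(B_0\to B_2)\le\operatorname{rank}(C_0\to C_1)+\operatorname{rank}(A_1\to A_2).\tag{A.6}$$
Indeed, the kernel of $B_0\to C_1$ has codimension at most the first term. Its image in $B_1$ comes from $A_1$, so its image in $B_2$ has dimension at most the second term.

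Put $W_a^{-1}=V_a$. For $-1\le j\le n+1$, let $E^j$ be the total complex of
$$\bigoplus_{\sigma\in\mathcal N,\ \dim\sigma\le n}C_*(W_\sigma^j),$$
with the singular and Čech boundary maps. Let $E^j_p$ be the subcomplex given by $\dim\sigma\le p$. The map $F$ induces filtered chain maps $E^j\to E^{j+1}$, compatible with the augmentations to singular chains.

Without the restriction $\dim\sigma\le n$, the complex $E^{-1}$ would compute $H_*(V)$, by the generalized Mayer–Vietoris theorem [4, §15]. The restriction keeps every chain of total degree at most $n$, and $H_k(V)=0$ for $k>n$. Hence $H_*(E^{-1})\to H_*(V)$ is onto. The rank in the lemma is therefore at most $R_n$, where
$$R_p=\operatorname{rank}\big(H_*(E_p^{n-p})\to H_*(E_p^{n+1})\big),\qquad R_{-1}=0.$$
Apply (A.6) to the rows
$$H_*(E^j_{p-1})\to H_*(E^j_p)\to H_*(E^j_p/E^j_{p-1}),\qquad j=n-p,\ n-p+1,\ n+1.$$
Up to a shift in degree, the last group is $\bigoplus_{\dim\sigma=p}H_*(W^j_\sigma)$. So $R_p$ is at most $R_{p-1}$ plus the $p$th inner sum in the statement. Induction on $p$ completes the proof. $\square$

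**Proof of Lemma A.1.** Take the cover $(V_a)$ from Lemma A.5. Put
$$\rho_j=(1+\theta)^{3j}\rho,\qquad W_a^j=B(\Phi_{t_j}z_a,\rho_j),\qquad F=\Phi_h.$$
We have $\rho_j\le1.01\rho$ for $j\le n+1$. By (A.1), the hypotheses of Lemma A.6 hold. Moreover, the flow is a homotopy within $Y$ from the inclusion of $U(Z,\delta)$ to $F^{n+2}=\Phi_T$. It remains to bound each summand in Lemma A.6.

Fix a simplex $\sigma$, a vertex $a\in\sigma$, and $0\le j\le n$. Put
$$t=t(z_a,j),\qquad x'=\Phi_tz_a,\qquad r'=(1+\theta)\rho_j\in[\rho,2\rho].$$
We claim that $F:W_\sigma^j\to W_\sigma^{j+1}$ factors as
$$W_\sigma^j\xrightarrow{\ \Phi_{t-t_j}\ }B(x',r')\hookrightarrow B(x',(1+\theta)r')\xrightarrow{\ \Phi_{t_{j+1}-t}\ }W_\sigma^{j+1}.\tag{A.7}$$
The first arrow is given by (A.1). For the last, let $a'\in\sigma$. Since $V_a$ meets $V_{a'}$, we have
$$|z_az_{a'}|<4N^2\delta\le\theta\rho/4.$$
By (A.1), every point in the image of $B(x',(1+\theta)r')$ has distance from $\Phi_{t_{j+1}}z_{a'}$ less than
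$$(1+\theta/4)\big((1+\theta)^2\rho_j+\theta\rho/4\big)\le(1+\theta)^3\rho_j=\rho_{j+1}.$$
This proves (A.7).

The summand is therefore at most $c(x',r')$. Choose the largest of these bounds and multiply by the number of simplices. $\square$

**Proof of Lemma A.2.** Let $\varepsilon>0$. By (2.4), after adding a small constant, there is a smooth function $f$ with
$$\cosh|x\,\cdot|\le f\le\cosh|x\,\cdot|+\varepsilon,\qquad\operatorname{Hess}f\le f.$$
Let $y(s)$ be a trajectory of $-\nabla f$ starting in $B(x,r)$, and put $a=\cosh r+\varepsilon$. Then
$$\cosh|x\,y(s)|\le f(y(s))\le a.$$
For small $\varepsilon$, all these trajectories stay in $B(x,(1+\theta/4)r)$.

Fix $q\in O$. Let $\gamma$ be any minimizing unit-speed geodesic from $y=y(s)$ to $q$, and let $\ell$ be its length. Since $(f\circ\gamma)''\le f\circ\gamma$,
$$f(q)\le f(y)\cosh\ell+\langle\nabla f(y),\gamma'(0)\rangle\sinh\ell.$$
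Put $u(s)=\cosh|y(s)\,q|$. By the first variation formula, the right derivative of $u$ equals $\langle\nabla f,\gamma'(0)\rangle\sinh\ell$ for one such geodesic. Hence
$$u'\ge f(q)-f(y)u\ge\cosh|xq|-au.$$
The function $u$ is Lipschitz and positive, so integration gives
$$u(s)\ge(1-e^{-as})\frac{\cosh|xq|}{a}.$$
As $\varepsilon\to0$ and $s\to\infty$, the right side tends, uniformly in $q\in O$, to
$$\frac{\cosh|xq|}{\cosh r}\ge\cosh|xq|-\cosh(1/5)\frac{r^2}{2}\ge\cosh|xq|-0.52r^2.$$
For suitable $\varepsilon$ and $s$, the flow therefore takes all of $B(x,r)$ into $K(x,r)$. $\square$

**Proof of Lemma A.3.** Put
$$\rho=N^{-32}r,\qquad\alpha=N^{-24},\qquad\tau=2\alpha,\qquad\bar w=w+N^{-2}\nu.$$
The measure $\bar w$ has mass at most $2$ and is supported in $O$. By (2.4), there is a smooth function $G$ on $M$ with
$$|G-P_{\bar w}|\le\rho^2,\qquad\operatorname{Hess}G\le3\ \text{ on }O.$$
Let $\Phi_t$ be the flow of $+\nabla G$.

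*Step 1: the flow moves the net only slightly.* Let $z\in Z$ and $y\in B(x,2r)$. By (A.3) and the definition of the core,
$$P_w(y)-P_w(z)\le6r^2.$$
Also,
$$N^{-2}|P_\nu(y)-P_\nu(z)|\le N^{-2}\sinh\big((N^2+2)r\big)\cdot4r\le5r^2.$$
Hence $G(y)-G(z)\le16r^2$.

Write $v(t)=|\nabla G(\Phi_tz)|$. As long as $t\le T$ and the trajectory stays in $B(x,2r)$, we have
$$\int_0^tv^2\le16r^2,\qquad\int_0^tv\le4r\sqrt T\le\theta r/4.\tag{A.8}$$
So the trajectory cannot leave that ball before time $T$. In fact,
$$|x\,\Phi_tz|\le(1+\theta/2)r\qquad(0\le t\le T).$$
Thus $Y=B(x,(1+\theta)r)$ contains every ball $B(\Phi_tz,5\rho)$.

Since $\operatorname{Hess}G\le3$ on $O$, the flow increases the length of a curve at relative rate at most $3$ while the curve stays in $O$. We have $e^{3T}\le1+\theta/4$. A curve of length less than $4\rho$ starting at $\Phi_tz$ therefore stays within $5\rho$ of the trajectory, and hence in $O$. This proves (A.1).

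*Step 2: in each time window, the trajectory is nearly straight somewhere.* We have
$$(v^2)'=2\operatorname{Hess}G(\nabla G,\nabla G)\le6v^2.$$
Averaging over $[t-h,t]$ and using (A.8), we obtain
$$v(t)^2\le32r^2/h\qquad(h\le t\le T).\tag{A.9}$$
Put $m(t)=\tau^{-1}\int_t^{t+\tau}v^2$, and fix $0\le j\le n$. Since $\tau<h/2$, Fubini's theorem and (A.9) give
$$\int_{t_j}^{t_j+h/2}(v^2-m)\le\int_{t_j}^{t_j+\tau}v^2\le32\tau r^2/h.$$
So we can choose $t=t(z,j)\in[t_j,t_j+h/2]$ with
$$v(t)^2-m(t)\le64\tau r^2/h^2.$$

Put $p=\Phi_tz$, $q=\Phi_{t+\tau}z$ and $m=m(t)$. Write $q=\exp_p\zeta$ with $|\zeta|=|pq|$. By Cauchy–Schwarz, $|\zeta|^2\le\tau^2m$. This geodesic lies in $O$ by (A.8), so
$$\tau m=G(q)-G(p)\le\langle\nabla G(p),\zeta\rangle+\tfrac32|\zeta|^2.$$
Expanding the square gives
$$\Big|\nabla G(p)-\frac\zeta\tau\Big|^2\le v(t)^2-m+3\tau m\le\frac{100\tau r^2}{h^2}.$$
Consequently,
$$\alpha\Big|\nabla G(p)-\frac\zeta\tau\Big|\le10\sqrt2\,N^{-33}r\le\rho.\tag{A.10}$$

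*Step 3: one new mass restores the balance.* Let $\delta_q$ be the unit mass at $q$, and define
$$w'=\alpha\bar w+\frac{|\zeta|}{2\sinh|\zeta|}\,\delta_q.$$
The coefficient of $\delta_q$ is read as $1/2$ if $\zeta=0$. The measure $w'$ is supported in $O$ and has mass at most $2\alpha+1/2\le1$.

Let $r'\in[\rho,2\rho]$. Then $B(p,N^2r')\subset B(x,3r)\subset O$, so $(p,r')$ satisfies (A.2). Let $y=\exp_p\xi$ with $|\xi|<2r'$. Use (2.2), the Hessian bound for $G$, and $\alpha/\tau=1/2$. Together with (A.10), these give
$$
\begin{aligned}
P_{w'}(y)-P_{w'}(p)
&\le\alpha\Big\langle\nabla G(p)-\frac\zeta\tau,\xi\Big\rangle+\big(1.5\alpha+0.275\big)|\xi|^2+2\alpha\rho^2\\
&\le2r'^2+1.2r'^2+2\alpha r'^2\le5r'^2.
\end{aligned}
$$
So $(p,r',w')$ is balanced and satisfies parts 1 and 2 of the lemma. This holds for every $z\in Z$, every $0\le j\le n$, and every $r'\in[\rho,2\rho]$.

*Step 4: selecting the next ball.* Put $\delta=N^{-4}\rho=N^{-36}r$. By maximality of $Z$, we have $K(x,r)\subset U(Z,\delta)$. Lemma A.2 therefore gives
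$$c(x,r)\le b(U(Z,\delta),Y).$$
Apply Lemma A.1 with the times from Step 2. It selects one of the triples from Step 3 for which part 3 holds. $\square$

**Proof of Lemma A.4.** Put
$$\delta=N^{-36}r,\qquad t=r/\bar r,\qquad u(z,q)=\psi(z,q)-\psi(x,q).$$
For $z\in Z$ and $q\in O$, the definition of the core gives $u(z,q)+r^2\ge0$. By (A.3),
$$\int\big(u(z,q)+r^2\big)\,dw(q)\le6r^2.$$
Call a pair $(z,q)\in Z\times Q$ *good* if
$$u(z,q)\le24N^{24g+2}r^2.$$
Since $w\ge N^{-24g-2}\nu_Q$, Markov's inequality shows that each $z$ belongs to at least $\frac34|Q|$ good pairs.

For every good pair, choose a minimizing geodesic from $z$ to $q$. Let $y=y(z,q)$ be its point with $\sinh|zy|=t\sinh|yq|$. We show that these points are distinct and form the required frame.

*Location.* We have $|zq|\le(5k+2)\bar r\le1/N$. Hence
$$|zy|\le t\sinh|zq|\le(5k+2)(1+N^{-2})r\le(5k+3)r.$$
Since $|xz|<2r$, it follows that $y\in B(x,5(k+1)r)$.

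*Separation.* Let $y,y'$ come from distinct good pairs $(z,q),(z',q')$. Let $\Lambda,\Lambda'$ be the corresponding constants in (2.1). Two applications of that inequality give
$$\Lambda\Lambda'\cosh|yy'|\ge\cosh|zz'|+t\cosh|zq'|+t\cosh|z'q|+t^2\cosh|qq'|.$$
Moreover,
$$\Lambda\Lambda'\le\Gamma:=\frac{\Lambda^2+\Lambda'^2}{2}=(1+t)^2+t\psi(z,q)+t\psi(z',q')\le1+3t.$$
Replace $\Lambda\Lambda'$ by $\Gamma$ and subtract $\Gamma$ from both sides. This gives
$$\Gamma\,\psi(y,y')\ge\psi(z,z')+t^2\psi(q,q')+t\big[u(z,q')+u(z',q)-u(z,q)-u(z',q')\big],\tag{A.11}$$
because the terms $\psi(x,q)$ and $\psi(x,q')$ cancel in the bracket.

Either $z\ne z'$ or $q\ne q'$. In both cases,
$$\psi(z,z')+t^2\psi(q,q')\ge\Big(1-\frac{5k}{N^2}\Big)\frac{\delta^2}{2}.$$
The first two terms in the bracket are each at least $-r^2$. The last two are controlled by goodness. So the bracket is at least $-50N^{24g+2}r^2$. Since $t\le(2N^{-32})^g$ and $g\ge10$,
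$$50\,tN^{24g+2}r^2\le50N^2(2N^{-8})^{10}r^2\le N^{-76}r^2=N^{-4}\delta^2.$$
Substituting in (A.11), we obtain
$$\psi(y,y')\ge\Big(1-\frac{5k}{N^2}-2N^{-4}-3t\Big)\frac{\delta^2}{2}\ge\Big(1-\frac{5(k+1)}{N^2}\Big)\frac{\delta^2}{2}>0.$$
The points $y(z,q)$ are therefore distinct and form a frame of order $k+1$. There are at least $\frac34|Z||Q|$ of them. $\square$

## References

[1] Abresch, U. (1987). Lower curvature bounds, Toponogov's theorem, and bounded topology. II. *Ann. Sci. École Norm. Sup.* **20** 475–502.

[2] Awerbuch, B. and Peleg, D. (1990). Sparse partitions. In *Proc. 31st IEEE Symposium on Foundations of Computer Science* 503–513.

[3] Bobrowski, O., Mukherjee, S. and Taylor, J.E. (2017). Topological consistency via kernel estimation. *Bernoulli* **23** 288–328.

[4] Bott, R. and Tu, L.W. (1982). *Differential Forms in Algebraic Topology*. Springer.

[5] Cheeger, J. and Gromoll, D. (1972). On the structure of complete manifolds of nonnegative curvature. *Ann. of Math.* **96** 413–443.

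[6] Félix, Y., Halperin, S. and Thomas, J.-C. (2001). *Rational Homotopy Theory*. Springer.

[7] Greene, R.E. and Wu, H. (1979). $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions. *Ann. Sci. École Norm. Sup.* **12** 47–84.

[8] Gromov, M. (1981). Curvature, diameter and Betti numbers. *Comment. Math. Helv.* **56** 179–195.

[9] Grove, K. and Shiohama, K. (1977). A generalized sphere theorem. *Ann. of Math.* **106** 201–211.

[10] Petersen, P. (2016). *Riemannian Geometry*, 3rd ed. Springer.

[11] Petrunin, A. (2007). Semiconcave functions in Alexandrov's geometry. In *Surveys in Differential Geometry* **XI** 137–201.

[12] Sha, J.-P. and Yang, D.-G. (1989). Examples of manifolds of positive Ricci curvature. *J. Differential Geom.* **29** 95–103.

[13] Weiss, M. (1996). Curvature and finite domination. *Proc. Amer. Math. Soc.* **124** 615–622.

[14] Yamaguchi, T. (2012). Collapsing and essential coverings. arXiv preprint.
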